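\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[Second frequency of fixed membranes]{Second frequency of fixed membranes close to two balls:\\ sharp stability of the shape and of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp quantitative form of the Hong--Krahn--Szeg\H o inequality, according to which two disjoint equal balls minimize the second Dirichlet eigenvalue among open subsets of $\R^N$ of given volume. If $\mathcal A_2$ is the distance of a set from such pairs of balls, the eigenvalue deficit controls $\mathcal A_2^{(N+2)/2}$ for $N\geq3$ and $\mathcal A_2^2/\log(4/\mathcal A_2)$ for $N=2$. Both rates are optimal. This solves a problem of Brasco and De Philippis, the previously known exponent being $N+1$. In addition, every Dirichlet eigenvalue is stable with the optimal exponent $1/2$, and the attainable set of $(\lambda_1,\lambda_2)$ meets its horizontal tangent at the two-ball point with exact order $(N+2)/N$. The proofs reduce these questions, by a nodal decomposition, to a coupled two-ball problem.
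\end{abstract}
\maketitle

\section{Introduction}

In 1926, Krahn \cite{Krahn} showed that among fixed membranes of given volume the second frequency is lowest for two disjoint equal balls. The result was rediscovered by Hong \cite{Hong} and by P.~Szeg\H o, see \cite{Polya}. Let $N\geq2$, let $B\subset\R^N$ be the unit ball, of volume $\omega_N$, and let $\Theta$ be a union of two disjoint unit balls. Denoting by $\lambda_k$ the Dirichlet eigenvalues of $-\Delta$, the inequality reads
\begin{equation}\label{HKS}
\delta(\Omega):=\lambda_2(\Omega)-\lambda_2(\Theta)\geq0\quad\text{for every open }\Omega\subset\R^N\text{ with }|\Omega|=2\omega_N,
\end{equation}
where $\lambda_1(\Theta)=\lambda_2(\Theta)=\lambda_1(B)$.

For the first eigenvalue, stability is well understood. In 2015, Brasco, De Philippis and Velichkov \cite{BDV} proved that the Faber--Krahn deficit controls the square of the Fraenkel asymmetry. A proof with a computable constant has recently been given by Guerra, Machado and Ramos \cite{GMR}. Allen, Kriventsov and Neumayer \cite{AKN} also estimated the first eigenfunction, and Bucur, Lamboley, Nahon and Prunier \cite{BLNP} showed that the square root of the deficit controls the whole spectrum.

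For \eqref{HKS}, the corresponding results are not sharp. In 2012, Brasco and Pratelli \cite{BP} introduced the $2$-asymmetry
\[
\mathcal A_2(\Omega)=\inf\left\{\frac{|\Omega\triangle(B'\cup B'')|}{|\Omega|}:\ B',B''\text{ disjoint balls},\ |B'|=|B''|=\frac{|\Omega|}2\right\}.
\]
Their argument, combined with \cite{BDV}, gives $\delta(\Omega)\geq c\,\mathcal A_2(\Omega)^{N+1}$, while their examples exclude exponents below $(N+1)/2$. Finding the optimal exponent is one of the open problems in the survey of Brasco and De Philippis \cite{BD}. Concerning the spectrum, de Villeroch\'e \cite{dV} bounded $|\lambda_k(\Omega)-\lambda_k(\Theta)|$ by a small dimensional power of $\delta(\Omega)$, reaching the exponent $1/2$ when $\lambda_k(\Omega)\geq\lambda_k(\Theta)$. Finally, the set of attainable pairs $(\lambda_1,\lambda_2)$, studied by Wolf and Keller \cite{WK}, has a horizontal tangent at the point given by $\Theta$, see Brasco, Nitsch and Pratelli \cite{BNP}. As far as we know, the order of contact has not been determined.

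The aim of this paper is to obtain the optimal rate in all three questions. Hereafter, $c,C>0$ denote constants depending only on $N$. For $t\in(0,2]$, let
\[
\psi_N(t)=t^{\frac{N+2}2}\ \text{ if }N\geq3,\qquad \psi_2(t)=\frac{t^2}{\log(4/t)},
\]
and let $\psi_N(0)=0$. Our first main result reads as follows.

\begin{theorem}\label{thm-shape} {\rm (Stability of the shape)}
For every open set $\Omega\subset\R^N$ with $|\Omega|=2\omega_N$, one has
\begin{equation}\label{main}
\lambda_2(\Omega)-\lambda_2(\Theta)\geq c\,\psi_N\big(\mathcal A_2(\Omega)\big).
\end{equation}
\end{theorem}

Our approach resembles the scheme used by Krist\'aly and Mondino \cite{KM} for clamped plates on ${\sf RCD}(0,N)$ spaces, which goes back to Talenti \cite{Talenti} and Ashbaugh and Benguria \cite{AB}. One splits the domain according to the sign of an eigenfunction, replaces each part by a radial model, and retains the relations which couple the two models. The splitting is also present in Krahn's proof, but there the two balls do not interact. For stability they do, in two ways.

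The first coupling is that the model balls may overlap, although the nodal domains are disjoint. In \cite{BP} the overlap is estimated through its volume. We estimate it through its \emph{capacity}, which accounts both for the exponent $(N+2)/2$ and for the planar logarithm. To this end we approximate the gradient of the torsion function of each nodal domain by that of a paraboloid (Proposition \ref{prop-one}). This auxiliary estimate is derived from \cite{BDV}, and is in the spirit of the strong isoperimetric inequality of Fusco and Julin \cite{FJ}.

The second coupling is the flux through the nodal set, which allows eigenvalues of $\Omega$ to drop below those of $\Theta$. Its sharp estimate leads to the next result.

\begin{theorem}\label{thm-spectrum} {\rm (Stability of the spectrum)}
Let $\Omega\subset\R^N$ be open with $|\Omega|=2\omega_N$.
\begin{itemize}
\item[(i)] \emph{All eigenvalues.} For every $k\geq1$,
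\[
|\lambda_k(\Omega)-\lambda_k(\Theta)|\leq C\,k^{1+\frac4N}\lambda_2(\Omega)^{\frac12}\,\delta(\Omega)^{\frac12}.
\]
\item[(ii)] \emph{First eigenvalue.} One has $\lambda_1(\Theta)-\lambda_1(\Omega)\leq C\,\delta(\Omega)^{\frac N{N+2}}$.
\end{itemize}
\end{theorem}

The main step is Proposition \ref{prop-flux}. The gradients of the two paraboloids are parallel only on the line through their centers. Away from this line, functions with nearly these gradients cannot vanish on a common interface. We make this quantitative by integrating Jacobian determinants, an idea borrowed from the rigidity theory of incompatible wells, see Ball and James \cite{BJ} and Chaudhuri and M\"uller \cite{CM}. No regularity of $\Omega$ or of the nodal set is needed.

None of the above rates in the deficit can be improved.

\begin{theorem}\label{thm-sharp} {\rm (Sharpness)}
For all sufficiently small $t>0$ the following hold, the sets being open and of volume $2\omega_N$.
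\begin{itemize}
\item[(i)] There is $\Omega$ with $ct\leq\mathcal A_2(\Omega)\leq Ct$ and $\delta(\Omega)\leq C\psi_N(t)$.
\item[(ii)] There is $\Omega$ with $\lambda_3(\Theta)-\lambda_3(\Omega)\geq ct$ and $\delta(\Omega)\leq Ct^2$.
\item[(iii)] One has $c\,t^{\frac{N+2}N}\leq\inf\{\delta(\Omega):\lambda_1(\Omega)\leq\lambda_1(\Theta)-t\}\leq C\,t^{\frac{N+2}N}$.
\end{itemize}
\end{theorem}

In particular, in the plane every exponent larger than $2$ is admissible for $\mathcal A_2$, while the exponent $2$ is not. We make no claim of optimality for the constants or for the dependence on $k$.

\section{Preliminaries}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\|\cdot\|$ for the norm of $L^2(\R^N)$. Functions in $H^1_0$ are extended by zero. In this section $A,A'$ are nonempty open sets of finite measure.

\subsection{Torsion function}
Let $w_A\in H^1_0(A)$ solve $-\Delta w_A=1$ in $A$. The \emph{torsional rigidity} is
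\begin{equation}\label{torsion}
T(A)=\int w_A=\|\nabla w_A\|^2=\max_{v\in H^1_0(A)}\left(2\int v-\|\nabla v\|^2\right).
\end{equation}
The function $w_A$ is positive in $A$, increases with $A$, and satisfies $\Delta w_A\geq-1$ in the sense of distributions on $\R^N$. Moreover, $w_B=\max(q,0)$, where
\[
q(x)=\frac{1-|x|^2}{2N}.
\]
We use the inequalities of Saint-Venant, Kohler-Jobin and P\'olya (see \cite{Brasco,BD}), namely
\begin{equation}\label{classical}
\frac{T(A)}{T(B)}\leq\left(\frac{|A|}{\omega_N}\right)^{\frac{N+2}N},\qquad
\frac{T(A)}{T(B)}\geq\left(\frac{\lambda_1(B)}{\lambda_1(A)}\right)^{\frac{N+2}2},\qquad
\lambda_1(A)T(A)\leq|A|.
\end{equation}
We also use the sharp quantitative Saint-Venant inequality of \cite{BDV}:
\begin{equation}\label{BDV}
T(B)-T(A)\geq c\inf_{x\in\R^N}|A\triangle B_1(x)|^2\qquad\text{whenever }|A|=\omega_N.
\end{equation}
Finally, by the Faber--Krahn inequality,
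\begin{equation}\label{FK}
\|v\|\leq C\,|\{v\neq0\}|^{1/N}\|\nabla v\|,\qquad v\in H^1(\R^N).
\end{equation}

\subsection{Eigenvalues of nested sets}
According to Cheng and Yang \cite{CY},
\begin{equation}\label{CY}
\lambda_k(A)\leq Ck^{2/N}\lambda_1(A).
\end{equation}
The next estimate is a version of a lemma of Bucur \cite{Bucur}, see also \cite{BLNP}. We include its short proof.

\begin{lemma}\label{lem-nested}
If $A\subset A'$, then $0\leq\lambda_k(A)-\lambda_k(A')\leq C\lambda_k(A)^{2+N/2}\big(T(A')-T(A)\big)$.
\end{lemma}

\begin{proof}
Let $G,G'$ be the Green operators of $A,A'$, acting on $L^2(A')$. By the maximum principle, $G'-G$ preserves positivity. Let $u$ lie in the span of the first $k$ eigenfunctions of $A'$, with $\|u\|=1$. The Gaussian bound for the heat kernel at time $1/\lambda_k(A')$ gives $\|u\|_\infty^2\leq C\lambda_k(A')^{N/2}$. Hence
\[
\langle(G'-G)u,u\rangle\leq\|u\|_\infty^2\langle(G'-G)1,1\rangle\leq C\lambda_k(A')^{N/2}\big(T(A')-T(A)\big).
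\]
By the max-min principle, the last expression bounds $\lambda_k(A')^{-1}-\lambda_k(A)^{-1}$. Since $\lambda_k(A')\leq\lambda_k(A)$, the claim follows.
\end{proof}

\section{Coupled problem: from $\Omega$ to two balls}

\subsection{Fine analysis of one almost optimal set}

\begin{proposition}\label{prop-one}
There is $\delta_0=\delta_0(N)>0$ with the following property. Let $0<\delta\leq\delta_0$, and let $A$ be open with $|A|\leq\omega_N+\delta$ and $T(A)\geq T(B)-\delta$. After a translation of $A$, there is an open set $D\subset A\cap B_2$ such that $w=w_D$ and $\xi=\one_D\nabla(w-q)$ satisfy
\begin{gather}
T(D)\geq T(B)-C\delta,\qquad|D|\geq\omega_N-C\delta,\label{one-a}\\
|D\triangle B|+\|w-w_B\|_{L^1}+T(D\cup B)-T(B)\leq C\sqrt\delta,\label{one-b}\\
\|\xi\|^2+\big|B_{1/2}\cap\{w<\tfrac1{4N}\}\big|\leq C\delta.\label{one-c}
\end{gather}
\end{proposition}

\begin{proof}
Let $s\in(0,1/4)$ be a dimensional constant, to be fixed in Step 3. Until then, the dependence of constants on $s$ is displayed.
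\smallskip

\textbf{Step 1.} \emph{Choice of the center.} By the Saint-Venant inequality, $|A|\geq\omega_N-C\delta$. The same inequality shows that, for open $A'\subset A$ and $\eta\geq0$,
\begin{equation}\label{volume-loss}
T(A')\geq T(B)-\eta\quad\Longrightarrow\quad|A\setminus A'|\leq C(\delta+\eta).
\end{equation}
Applying \eqref{BDV} to a dilate of $A$, we translate $A$ so that $|A\triangle B|\leq C\sqrt\delta$. Then $T(A\cup B)\leq T(B)+C\sqrt\delta$ by \eqref{classical}. For $A'\subset A$, both $w_{A'}$ and $w_B$ lie below $w_{A\cup B}$, so
\begin{equation}\label{L1}
\|w_{A'}-w_B\|_{L^1}\leq2T(A\cup B)-T(A')-T(B)\leq C\sqrt\delta+T(B)-T(A').
\end{equation}

\textbf{Step 2.} \emph{Removal of the distant part.} Let $\rho=\delta^{1/(2N+4)}$, and take $\delta_0$ so small that $\rho<s/2$. If $x\in A$ and $|x|\geq1+s/2$, then $B_\rho(x)$ is disjoint from $B$. The mean value inequality and \eqref{L1} with $A'=A$ give
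\[
w_A(x)\leq C\rho^2+C\rho^{-N}\sqrt\delta\leq C\delta^{\frac1{N+2}}.
\]
For $0\leq k\leq N+3$, set
\[
r_k=1+\frac s2+\frac{ks}{2(N+3)},\qquad v_k=|A\setminus B_{r_k}|,\qquad\tau_k=T(A)-T(A\cap B_{r_k}).
\]
Let $\vartheta$ be the radial cut-off equal to $1$ on $B_{r_k}$, equal to $0$ outside $B_{r_{k+1}}$, and affine in $|x|$ in between. We have $\|\nabla(\vartheta w_A)\|^2=\int\vartheta^2w_A+\int w_A^2|\nabla\vartheta|^2$. Testing \eqref{torsion} with $\vartheta w_A$ therefore yields
\[
\tau_{k+1}\leq\int(1-\vartheta)^2w_A+\int w_A^2|\nabla\vartheta|^2\leq C_s\delta^{\frac1{N+2}}v_k.
\]
By \eqref{volume-loss}, $v_{k+1}\leq C(\delta+\tau_{k+1})$. Iterating, we obtain $v_{N+2}\leq C_s\delta$ and $\tau_{N+3}\leq C_s\delta$. Thus $D=A\cap B_{1+s}$ satisfies \eqref{one-a} and \eqref{one-b} with constants $C_s$, by \eqref{volume-loss} and \eqref{L1}.
\smallskip

\textbf{Step 3.} \emph{The gradient estimate.} Put $h=w-q$, and note that $\nabla w=\one_D\nabla q+\xi$ a.e. We have $\int\nabla w\cdot\nabla q=T(D)$ and $|\nabla q|^2=N^{-2}-2q/N$. Hence
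\begin{equation}\label{moment}
\|\xi\|^2=\int_D|\nabla q|^2-T(D)=\frac{|D|-\omega_N}{N^2}+T(B)-T(D)+\frac2NM\leq C_s\delta+\frac2NM,
\end{equation}
where $M=\int_{D\triangle B}|q|$.

Let $I=\int_{B_{1-s}}h^2$. On $B_{1-s}\setminus D$ one has $|h|=q\geq cs$. Consequently,
\[
\int_{B_{1-s}\setminus D}q\leq\frac{CI}s,\qquad\int_{B_{1-s}}|\nabla h|^2\leq\|\xi\|^2+\frac{CI}{s^2}.
\]
For every $\gamma>0$, compactness of the embedding $H^1\subset L^2$ on a ball gives
\[
I\leq\gamma\int_{B_{1-s}}|\nabla h|^2+C_{s,\gamma}\|h\|^2_{L^1(B_{1-s})}.
\]
Together with \eqref{one-b}, it follows for $\gamma\leq cs^2$ that
\begin{equation}\label{interior}
I\leq2\gamma\|\xi\|^2+C_{s,\gamma}\delta.
\end{equation}

Choose $r_*\in(1-2s,1-s)$ with $\int_{\partial B_{r_*}}h^2\leq I/s$. For a.e.\ $\theta\in\mathbb S^{N-1}$, the function $g(r)=w(r\theta)$ is absolutely continuous on $[r_*,1+s]$ and vanishes at $1+s$. Up to a null set, it is positive exactly where $r\theta\in D$, and
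\begin{equation}\label{ray}
g'(r)=-\frac rN\one_{\{g>0\}}+\xi(r\theta)\cdot\theta.
\end{equation}
Let $m=|h(r_*\theta)|+\int_{r_*}^{1+s}|\xi(r\theta)|\dd r$. The ray meets $D\triangle B$ in three parts.

If $g(r)=0$ with $r\in(r_*,1)$, integration of \eqref{ray} over $(r_*,r)$ gives $q(r\theta)\leq m$. These zeros therefore lie in an interval of length at most $2Nm$.

Next, let $\varrho$ be the first zero of $g$ in $[1,1+s]$. Integration over $(r_*,\varrho)$ gives
\[
|q(\varrho\theta)|=\int_1^\varrho\frac rN\dd r\leq\int_{r_*}^1\frac rN\one_{\{g=0\}}\dd r+m\leq3m.
\]
In particular, $\varrho-1\leq3Nm$.

Finally, let $L$ be the length of $\{g>0\}\cap(\varrho,1+s)$. Integration over $(\varrho,1+s)$ and the Cauchy--Schwarz inequality give $L\leq N^2\int|\xi|^2\dd r$. On this part $|q|\leq s$.

Adding the three contributions and using $m^2\leq2h(r_*\theta)^2+6s\int|\xi|^2\dd r$, we find
\[
\int_{r_*}^{1+s}(|q|\one_{D\triangle B})(r\theta)\dd r\leq C\,h(r_*\theta)^2+Cs\int_{r_*}^{1+s}|\xi(r\theta)|^2\dd r.
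\]
Integration in $\theta$ yields $M\leq Cs\|\xi\|^2+CI/s$, with $C$ independent of $s$. We insert this and \eqref{interior} into \eqref{moment}, and fix first $s$ and then $\gamma$ small enough to absorb $\|\xi\|^2$. It follows that $\|\xi\|^2+I\leq C\delta$. Since $q\geq\frac3{8N}$ on $B_{1/2}$, Chebyshev's inequality completes the proof of \eqref{one-c}.
\end{proof}

\subsection{Nodal decomposition}\label{sec-nodal}
Let $|\Omega|=2\omega_N$, and fix a number $\delta>0$ with $\delta(\Omega)\leq\delta\leq\delta_1$, where $\delta_1=\delta_1(N)$ is small. When $\delta(\Omega)>0$ one may take $\delta=\delta(\Omega)$; otherwise we let $\delta\to0$ in the final estimates.

Let $u_1\geq0$ and $u_2$ be orthogonal eigenfunctions for $\lambda_1(\Omega)$ and $\lambda_2(\Omega)$. If $u_2$ changes sign, set $A_\pm=\{\pm u_2>0\}$. Otherwise, set $A_+=\{u_1>0\}$ and $A_-=\{u_2\neq0\}$. In both cases $A_\pm$ are disjoint open subsets of $\Omega$ with $\lambda_1(A_\pm)\leq\lambda_2(\Omega)$.

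By \eqref{classical}, $T(A_\pm)\geq T(B)-C\delta$ and $|A_\pm|\geq\omega_N-C\delta$. Disjointness then gives $|A_\pm|\leq\omega_N+C\delta$. Proposition \ref{prop-one}, applied with $C\delta$ in place of $\delta$, provides centers $x_\pm$ and disjoint open sets $D_\pm\subset A_\pm\cap B_2(x_\pm)$. We write
\[
B_\pm=B_1(x_\pm),\qquad q_\pm=q(\cdot-x_\pm),\qquad w_\pm=w_{D_\pm},\qquad\xi_\pm=\one_{D_\pm}\nabla(w_\pm-q_\pm).
\]
These objects satisfy the translates of \eqref{one-a}--\eqref{one-c}. The remainder $D_0=\Omega\setminus(D_+\cup D_-)$ satisfies
\begin{equation}\label{D0}
|D_0|\leq C\delta.
\end{equation}
Choose coordinates $x=(x_1,y)\in\R\times\R^{N-1}$ in which $x_\pm=\pm d\,\mathbf e_1$ with $d\geq0$. By \eqref{one-b} and disjointness, $|B_+\cap B_-|\leq C\sqrt\delta$. Hence $d\geq1/2$ if $\delta_1$ is small enough.

\section{Overlap of the two balls: proof of Theorem \ref{thm-shape}}

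We keep the notation of \S\ref{sec-nodal}. The first coupling is estimated as follows.

\begin{proposition}\label{prop-overlap}
If $d=1-\varepsilon<1$, then $\psi_N(\varepsilon)\leq C\delta$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A one-sided potential estimate.} Let $f_\pm=|\xi_\pm|+\one_{B_{1/2}(x_\pm)\setminus D_\pm}$. By \eqref{one-c}, $\|f_\pm\|\leq C\sqrt\delta$. We claim that
\begin{equation}\label{potential}
(q_\pm-w_\pm)(x)\leq C\sqrt\delta+C\int_{B_\pm}\frac{f_\pm(z)}{|x-z|^{N-1}}\dd z\qquad\text{for a.e.\ }x\in B_\pm.
\end{equation}
We consider the sign $+$. For a.e.\ pair $x\in B_+$, $x'\in B_{1/2}(x_+)$, writing $z_t=x+t(x'-x)$, we have
\[
(q_+-w_+)(x)=(q_+-w_+)(x')+\int_0^1\big(\xi_+-\one_{\R^N\setminus D_+}\nabla q_+\big)(z_t)\cdot(x'-x)\dd t.
\]
The function $t\mapsto|z_t-x_+|$ is convex. Wherever it increases, it is at most $|x'-x_+|<1/2$. Thus $\nabla q_+(z_t)\cdot(x'-x)\geq0$ whenever $z_t\notin B_{1/2}(x_+)$, and the integrand is at most $f_+(z_t)|x'-x|$. Averaging over $x'$ in polar coordinates centered at $x$ and using \eqref{one-b}, we obtain \eqref{potential}.
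\smallskip

\textbf{Step 2.} \emph{Integration over the overlap.} Let $L=\{|x_1|<\varepsilon/4,\ |y|<\sqrt\varepsilon/2\}$. On $L$ we have $|x-x_\pm|^2\leq1-\varepsilon/2$, so $q_\pm\geq\varepsilon/(4N)$. At a.e.\ point of $L$ at least one of $w_+,w_-$ vanishes. Add the right-hand sides of \eqref{potential}, average over $L$, and apply the Cauchy--Schwarz inequality. This gives
\[
\varepsilon\leq C\sqrt\delta\Big(1+\sum_\pm\|P\|_{L^2(B_\pm)}\Big),\qquad P(z)=\frac1{|L|}\int_L\frac{\dd x}{|x-z|^{N-1}}.
\]
Let $K(r)=r^{2-N}$ for $N\geq3$ and $K(r)=\log(4/r)$ for $N=2$. For $x,x'\in L$,
\[
\int_{B_\pm}\frac{\dd z}{|x-z|^{N-1}|x'-z|^{N-1}}\leq CK(|x-x'|)\leq CK(|y-y'|).
\]
The last kernel is locally integrable in $\R^{N-1}$. Its mean over $|y|,|y'|<\sqrt\varepsilon/2$ is at most $CK(\sqrt\varepsilon)$. Therefore $\varepsilon^2\leq C\delta K(\sqrt\varepsilon)$, which is the assertion.
\end{proof}

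\begin{proof}[Proof of Theorem \ref{thm-shape}]
Since $\mathcal A_2\leq2$, we may assume $\delta(\Omega)<\delta_1$. Let $\varepsilon=\max(1-d,0)$. Moving each of $B_\pm$ by $\varepsilon$ makes the two balls disjoint. Hence \eqref{one-b} and \eqref{D0} give $\mathcal A_2(\Omega)\leq C\max(\sqrt\delta,\varepsilon)$. The function $\psi_N$ is increasing and doubling, and $\psi_N(t)\leq Ct^2$. By Proposition \ref{prop-overlap},
\[
\psi_N(\mathcal A_2(\Omega))\leq C\big(\delta+\psi_N(\varepsilon)\big)\leq C\delta.\qedhere
\]
\end{proof}

\section{Flux between the two balls: proof of Theorem \ref{thm-spectrum}}

\subsection{The interaction energy}
We still use the notation of \S\ref{sec-nodal}, and set $D=D_+\cup D_-$.

\begin{proposition}\label{prop-flux}
The quantity $\E=T(\Omega)-T(D)$ satisfies $\E\leq C\delta^{\frac N{N+2}}$.
\end{proposition}

\begin{proof}
We may assume $\E\geq\delta$. Note also that $\E\leq C$ by \eqref{classical}. Let $W=w_D=w_++w_-$ and $\phi=w_\Omega-W\geq0$, so that $\E=\int\phi=\|\nabla\phi\|^2$. The flux of $W$ into $\Omega\setminus D$ is encoded by the linear form
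\[
\F(\eta)=\int\nabla\phi\cdot\nabla\eta=\int\eta-\int\nabla W\cdot\nabla\eta,\qquad\eta\in H^1_0(\Omega),
\]
which vanishes on $H^1_0(D)$.
\smallskip

\textbf{Step 1.} \emph{A test function with small support.} For $a\in\{1/2,1\}$, let $\zeta_a=\max(\phi-aW,0)$ and $Z_a=\{\zeta_a>0\}$. Since $\phi-\zeta_a=\min(\phi,aW)\in H^1_0(D)$, we have
\begin{equation}\label{zeta}
\F(\zeta_a)=\E,\qquad\|\nabla\zeta_a\|^2=\int\nabla(\phi-aW)\cdot\nabla\zeta_a=(1+a)\E-a\int\zeta_a\leq2\E.
\end{equation}
On $Z_{1/2}$ one has $W<2\phi$ and $\nabla W=2\nabla(\phi-\zeta_{1/2})$. Thus $\int_{Z_{1/2}}(|\nabla W|^2+W)\leq C\E$.

On the other hand, by \eqref{one-c} and \eqref{D0}, there is a set of measure at most $C\delta$ outside which the following holds in $\Omega$: the point belongs to one of $D_\pm$, and
\[
W\geq\tfrac1{4N}\ \text{ on }D_\pm\cap B_{1/2}(x_\pm),\qquad|\nabla W|\geq\tfrac1{4N}\ \text{ on }D_\pm\setminus B_{1/2}(x_\pm).
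\]
It follows that $|Z_{1/2}|\leq C\E$.

From now on, write $\zeta=\zeta_1$ and $Z=Z_1$. We have $\zeta\leq\zeta_{1/2}$ everywhere and $W\leq2\zeta_{1/2}$ on $Z$. Hence \eqref{FK} and \eqref{zeta} give
\begin{equation}\label{zeta-L2}
\int\zeta^2+\int_ZW^2\leq C\E^{1+\frac2N}.
\end{equation}

\textbf{Step 2.} \emph{The support near the axis.} Let $0<\ell\leq1/8$ and $\mathcal C=\{|y|<2\ell\}$. We claim that, for every $t>0$,
\begin{equation}\label{tube}
|Z\cap\mathcal C|\leq C\big(\E^{1+\frac2N}t^{-2}+t\ell^{N-1}+\delta\big).
\end{equation}
The sets $Z\cap\{W\geq t\}$ and $D_0$ are controlled by \eqref{zeta-L2} and \eqref{D0}. By symmetry, it remains to estimate $Y=D_+\cap\mathcal C\cap\{w_+<t\}$.

If $t\geq\frac1{4N}$, then $|Y|\leq C\ell^{N-1}\leq Ct\ell^{N-1}$. Otherwise, $|Y\cap B_{1/2}(x_+)|\leq C\delta$ by \eqref{one-c}. Integration by parts in $x_1$ gives
\[
\int_Y(d-x_1)\partial_1w_+=\int_{\mathcal C}\min(w_+,t)\leq Ct\ell^{N-1}.
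\]
On $Y$ we have $\partial_1w_+=(d-x_1)/N+\xi_+\cdot\mathbf e_1$. By Young's inequality, $\int_Y(d-x_1)^2\leq C(t\ell^{N-1}+\delta)$. Since $(d-x_1)^2\geq3/16$ on $\mathcal C\setminus B_{1/2}(x_+)$, the claim follows.
\smallskip

\textbf{Step 3.} \emph{Localization.} If $\eta\in H^1_0(\Omega)$ vanishes a.e.\ on one of $D_\pm$, then
\begin{equation}\label{one-side}
|\F(\eta)|\leq C\sqrt\delta\,\|\nabla\eta\|.
\end{equation}
Indeed, suppose that $\eta=0$ on $D_+$. Take a smooth compactly supported field $X$ with $X=\nabla q_-$ on $B_2(x_-)$ and $\|X\|_{C^1}\leq C$. As $1+{\rm div}\,X=0$ on $D_-$,
\[
\F(\eta)=\int_{D_0}\big((1+{\rm div}\,X)\eta+X\cdot\nabla\eta\big)-\int\xi_-\cdot\nabla\eta.
\]
Now \eqref{one-side} follows from \eqref{one-c}, \eqref{D0} and \eqref{FK}.

Let $\vartheta:\R^N\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B_2(x_+)$ and to $0$ outside $B_3(x_+)$. Put $\eta_0=\vartheta\zeta$. Then $\|\nabla\eta_0\|\leq C\sqrt\E$, and $\zeta-\eta_0$ vanishes on $D_+$. By \eqref{zeta} and \eqref{one-side},
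\begin{equation}\label{localized}
\E\leq|\F(\eta_0)|+C\sqrt{\delta\E}.
\end{equation}
If $d\geq5/2$, then $\eta_0$ vanishes on $D_-$, and \eqref{one-side} gives $\E\leq C\delta$. We may therefore assume $1/2\leq d<5/2$, in which case $\eta_0$ vanishes outside $B_6$.
\smallskip

\textbf{Step 4.} \emph{Incompatibility of the two gradients.} Let $\eta\in H^1_0(\Omega)$ vanish outside $B_6$. In this step, $\approx$ denotes equality up to an error of size at most $C\sqrt\delta\|\nabla\eta\|$. Write $\chi=\one_{D_+}$. On $\Omega$,
\[
\nabla w_+=\chi\nabla q_++\xi_+,\qquad\nabla w_-=(1-\chi)\nabla q_-+\big(\xi_--\one_{D_0}\nabla q_-\big).
\]
Both remainders have norm at most $C\sqrt\delta$ in $L^2(\Omega\cap B_6)$. Since $\int\nabla q_-\cdot\nabla\eta=\int\eta$ and $\nabla(q_+-q_-)=\frac{2d}N\mathbf e_1$, we obtain
\begin{equation}\label{F-chi}
\F(\eta)\approx-\frac{2d}N\int\chi\,\partial_1\eta.
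\end{equation}
Fix $j\geq2$. For $v\in H^1_{\rm loc}(\R^N)$, the Jacobian $J(v)=\partial_1v\,\partial_j\eta-\partial_jv\,\partial_1\eta$ has zero integral. Taking $v=w_+$ gives $\int\chi J(q_+)\approx0$. Taking $v=w_-$ and $v=q_-$ gives $\int\chi J(q_-)\approx0$. Explicitly,
\[
\int\chi\big((\pm d-x_1)\partial_j\eta+x_j\partial_1\eta\big)\approx0.
\]
The difference of these two relations shows that $\int\chi\,\partial_j\eta\approx0$. Applying this fact to $x_1\eta$ and using \eqref{FK}, we also get $\int\chi x_1\partial_j\eta\approx0$. The sum of the two relations then yields
\begin{equation}\label{incompatible}
\left|\int\chi\,x_j\partial_1\eta\right|\leq C\sqrt\delta\,\|\nabla\eta\|,\qquad j=2,\dots,N.
\end{equation}

\textbf{Step 5.} \emph{Conclusion.} Let $\beta=\beta(y)\in[0,1]$ be $\ell^{-1}$-Lipschitz, equal to $1$ for $|y|\leq\ell$ and to $0$ for $|y|\geq2\ell$. For $j\geq2$, put $\eta_j=(1-\beta)x_j|y|^{-2}\eta_0$. Then $\sum_{j\geq2}x_j\partial_1\eta_j=(1-\beta)\partial_1\eta_0$. Moreover, by \eqref{zeta-L2},
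\[
\|\nabla\eta_j\|\leq C\big(\ell^{-1}+\ell^{-2}\E^{1/N}\big)\sqrt\E.
\]
We estimate $\int\chi(1-\beta)\partial_1\eta_0$ by \eqref{incompatible}. For the remaining part, we use
\[
\left|\int\chi\beta\,\partial_1\eta_0\right|\leq|Z\cap\mathcal C|^{1/2}\|\nabla\eta_0\|.
\]
Combining these bounds with \eqref{tube}, \eqref{localized} and \eqref{F-chi}, we arrive at
\[
\sqrt\E\leq C\sqrt\delta\,\big(\ell^{-1}+\ell^{-2}\E^{1/N}\big)+C\big(\E^{1+\frac2N}t^{-2}+t\ell^{N-1}\big)^{1/2}.
\]
Choose $\ell=\kappa^3\E^{1/N}$ and $t=\kappa^{-1}\E^{1/N}$, where $\kappa\in(0,1)$ is small enough to have $\ell\leq1/8$. Since $3(N-1)-1\geq2$,
\[
\sqrt\E\leq C\kappa^{-6}\sqrt\delta\,\E^{-1/N}+C\kappa\sqrt\E.
\]
For a small dimensional $\kappa$ the last term is absorbed, and $\E^{(N+2)/N}\leq C\delta$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm-spectrum}}
If $\delta(\Omega)\geq\delta_1$, then $\delta(\Omega)\geq c\lambda_2(\Omega)$. In this case (i) follows from \eqref{CY}, and (ii) is immediate.

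Assume $\delta(\Omega)<\delta_1$. By \eqref{classical} and \eqref{one-a}, $\lambda_1(D_\pm)\leq C$. Hence, by \eqref{CY}, the first $k$ eigenvalues of $D$, $D_\pm$ and $B$ are at most $Ck^{2/N}$. Lemma \ref{lem-nested} and Proposition \ref{prop-flux} give
\begin{equation}\label{Omega-D}
0\leq\lambda_k(D)-\lambda_k(\Omega)\leq Ck^{1+\frac4N}\delta^{\frac N{N+2}}.
\end{equation}
Next, apply Lemma \ref{lem-nested} to the inclusions of $D_\pm$ and of $B_\pm$ in $D_\pm\cup B_\pm$. By \eqref{one-a} and \eqref{one-b},
\[
|\lambda_i(D_\pm)-\lambda_i(B)|\leq Ck^{1+\frac4N}\sqrt\delta,\qquad i\leq k.
\]
The spectrum of $D$ is obtained by merging those of $D_+$ and $D_-$. The same bound therefore holds for $|\lambda_k(D)-\lambda_k(\Theta)|$. Since $N/(N+2)\geq1/2$, this and \eqref{Omega-D} prove (i).

Finally, $|D_\pm|\leq\omega_N+C\delta$, so the Faber--Krahn inequality gives $\lambda_1(D)\geq\lambda_1(B)-C\delta$. Together with \eqref{Omega-D} for $k=1$, this proves (ii). \hfill$\square$

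\section{Examples: proof of Theorem \ref{thm-sharp}}

For sets of arbitrary volume we put $\delta(\Omega)=(|\Omega|/2\omega_N)^{2/N}\lambda_2(\Omega)-\lambda_1(B)$. Both $\delta$ and $\mathcal A_2$ are then invariant under dilations. The following standard computation bounds the deficit in all three examples.

\begin{lemma}\label{lem-deform}
Let $V:\R^N\to\R^N$ be $\frac12$-Lipschitz, and let $D=({\rm Id}+V)(B)$. Then
\[
\left(\frac{|D|}{\omega_N}\right)^{2/N}\lambda_1(D)\leq\lambda_1(B)+C\int_B|\nabla V|^2.
\]
\end{lemma}

\begin{proof}
Let $u$ be the normalized first eigenfunction of $B$, and let $\lambda=\lambda_1(B)$. Use $u\circ({\rm Id}+V)^{-1}$ as a test function and change variables. Taylor expansion in $\nabla V$ bounds the left-hand side by
\[
\lambda+\int_BS:\nabla V+\frac{2\lambda}{N\omega_N}\int_B{\rm div}\,V+C\int_B|\nabla V|^2,\qquad S=(|\nabla u|^2-\lambda u^2){\rm Id}-2\nabla u\otimes\nabla u.
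\]
The tensor $S$ is divergence free, so
\begin{equation}\label{Rellich}
\int_BS:\nabla V=-\int_{\partial B}|\nabla u|^2\,V\cdot x.
\end{equation}
On $\partial B$ the function $|\nabla u|^2$ is constant. Taking $V=x$ in \eqref{Rellich} shows that it equals $2\lambda/(N\omega_N)$. Hence the two linear terms cancel.
\end{proof}

Below, $\varepsilon>0$ is small, $x_\pm=\pm(1-\varepsilon)\mathbf e_1$ and $B_\pm=B_1(x_\pm)$.

\subsection{Two dented balls: proof of (i)}
Let $\ell=2\sqrt\varepsilon$. Define $\beta=1$ on $B_\ell$ and, for $|x|\geq\ell$,
\[
\beta(x)=\max\Big(2-\frac{|x|}\ell,0\Big)\ \text{ if }N\geq3,\qquad\beta(x)=\max\Big(\frac{\log|x|}{\log\ell},0\Big)\ \text{ if }N=2.
\]
Put $V=\varepsilon\beta\mathbf e_1$ and $D=({\rm Id}+V)(B_+)$. Then $|\nabla V|\leq C\sqrt\varepsilon$ and $\int|\nabla V|^2\leq C\psi_N(\varepsilon)$. Since $B_+\cap\{x_1\leq0\}\subset B_\ell$, we have $D\subset\{x_1>0\}$.

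Let $\Omega$ be the union of $D$ and its reflection across $\{x_1=0\}$. Then $\lambda_2(\Omega)=\lambda_1(D)$, and Lemma \ref{lem-deform} gives $\delta(\Omega)\leq C\psi_N(\varepsilon)$. Following the endpoints of the chords parallel to $\mathbf e_1$, we see that
\[
|D\triangle B_+|\leq\varepsilon\int_{\partial B_+}\beta=o(\varepsilon).
\]
In particular, $\mathcal A_2(\Omega)\leq C\varepsilon$.

Suppose that $\mathcal A_2(\Omega)=o(\varepsilon)$ along a sequence $\varepsilon\to0$. Then there are disjoint balls $B',B''$ of radius $1+o(\varepsilon)$ with
\[
|(B'\cup B'')\triangle(B_+\cup B_-)|=o(\varepsilon).
\]
After relabeling, their centers $x',x''$ converge to $\mathbf e_1,-\mathbf e_1$. Of the four balls, only $B'$ and $B_+$ meet $\{x_1>1/2\}$. Their symmetric difference in that half-space has measure at least $c|x'-x_+|-o(\varepsilon)$. Thus $|x'-x_+|=o(\varepsilon)$, and likewise $|x''-x_-|=o(\varepsilon)$. It follows that $|x'-x''|=2-2\varepsilon+o(\varepsilon)$, contradicting disjointness. Hence $\mathcal A_2(\Omega)\geq c\varepsilon$, and (i) holds with $t=\varepsilon$ after a dilation.

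\subsection{Two ellipsoids: proof of (ii)}
Let $E={\rm diag}(e^t,e^{-t},1,\dots,1)B$, and let $\Omega$ consist of two disjoint translates of $E$. By Lemma \ref{lem-deform}, $\delta(\Omega)\leq Ct^2$. Moreover, $\lambda_3(\Omega)=\lambda_2(E)$ and $\lambda_3(\Theta)=\lambda_2(B)$.

Let $u$ be the normalized second eigenfunction of $B$ which is odd in $x_1$. Transplanting its positive and negative parts to $E$ gives
\[
\lambda_2(E)\leq\lambda_2(B)-2t\int_B\big((\partial_1u)^2-(\partial_2u)^2\big)+Ct^2.
\]
Identity \eqref{Rellich} holds for every eigenfunction. With $V=(x_1,-x_2,0,\dots,0)$, it shows that the last integral equals $\frac12\int_{\partial B}|\nabla u|^2(x_1^2-x_2^2)$. This is positive, because $|\nabla u|^2$ is a positive multiple of $x_1^2$ on $\partial B$. Claim (ii) follows.

\subsection{Two overlapping balls: proof of (iii)}
The lower bound is Theorem \ref{thm-spectrum}/(ii). For the upper bound we take $\Omega=B_+\cup B_-$, as in \cite{BNP,BP}, and estimate its deficit more precisely.

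Let $f(y)=\max\big(\sqrt{1-|y|^2}-1+\varepsilon,0\big)$ for $|y|\leq1$, and $f(y)=0$ otherwise. Let $\beta(x_1)$ equal $1$ for $x_1\leq0$, equal $0$ for $x_1\geq\sqrt\varepsilon$, and be affine in between. For $V=f\beta\mathbf e_1$, the map ${\rm Id}+V$ sends $B_+$ onto $D=B_+\cap\{x_1>0\}$. Furthermore, $|\nabla V|\leq C\sqrt\varepsilon$, and $V$ vanishes on $B_+$ outside a set of measure $C\varepsilon^{N/2}$. Since $|\Omega|=2|D|$ and $\lambda_2(\Omega)\leq\lambda_1(D)$, Lemma \ref{lem-deform} yields
\begin{equation}\label{ex-deficit}
\delta(\Omega)\leq C\varepsilon^{\frac{N+2}2}.
\end{equation}

Let $u_\pm$ be the positive normalized first eigenfunctions of $B_\pm$, and put $U=\max(u_+,u_-)$. Let $Q(v,v')=\int\nabla v\cdot\nabla v'-\lambda_1(B)\int vv'$. On $H=\Omega\cap\{x_1=0\}$ one has $\partial_1u_+\geq c$. By the Gauss--Green formula on the two halves of $\Omega$,
\[
Q(U,v)=-2\int_Hv\,\partial_1u_+,\qquad v\in H^1_0(\Omega).
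\]
In particular, $Q(U,U)\leq0$.

The ball $B_\rho$ with $\rho=\sqrt\varepsilon$ is contained in $\Omega$. For $v=\max(\rho-|x|,0)$ we have $Q(U,v)\leq-c\rho^N$ and $Q(v,v)\leq C\rho^N$. Testing with $U+\kappa v$, for a small dimensional $\kappa>0$, gives
\[
\lambda_1(\Omega)\leq\lambda_1(B)-c\,\varepsilon^{N/2}.
\]
Dilating $\Omega$ to volume $2\omega_N$ only decreases its eigenvalues. We choose $\varepsilon$ so that $c\varepsilon^{N/2}=t$ and apply \eqref{ex-deficit}. This proves (iii). \hfill$\square$

\end{document}
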